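\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage[totalwidth=14cm,totalheight=22cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[prop]{Remark}
\newtheorem{example}[prop]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S^2}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\C}{\mathcal C}
\newcommand{\hX}{\widehat X}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[Balanced graphs and geodesic triangulations of the sphere]{Balanced graphs and the space of geodesic triangulations of the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Connelly, Henderson, Ho and Starbird conjectured that the geodesic triangulations of the round sphere with fixed combinatorics form a space homotopy equivalent to $\SO(3)$. We prove this conjecture. More generally, for every $3$-connected planar graph with $n$ vertices, the space of its positively oriented geodesic drawings on the sphere with strictly convex faces is diffeomorphic to $\SO(3)\times\R^{2n-3}$. The main step is to make a given corner convex by sliding the vertices along meridians. An obstruction to doing so would be a balanced weighted graph, which we rule out by integrating it to a potential and truncating the potential.
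\end{abstract}

\maketitle

\section{Introduction}

A triangulation of a Riemannian surface is \emph{geodesic} if its edges are geodesic arcs. The geodesic triangulations isotopic to a given one form a finite-dimensional space, which can be seen as a discrete version of the identity component of the diffeomorphism group. For a convex polygon in the plane, with fixed boundary, this space is connected by Cairns \cite{Cai} and simply connected by Ho \cite{Ho}. Bloch, Connelly and Henderson \cite{BCH} showed that it is a Euclidean space, and deduced Smale's theorem \cite{Sma} on the diffeomorphisms of the disc.

In 1983, Connelly, Henderson, Ho and Starbird \cite{CHHS} conjectured that, on a closed orientable surface of constant curvature, the space of geodesic triangulations has the homotopy type of the identity component of the isometry group. This is now known for flat tori \cite{EL,LWZtori} and in negative curvature \cite{LWZ}. The present paper treats the remaining case, the round sphere $\Sph$, where the expected homotopy type is that of $\SO(3)$. As is usual in this problem, every triangle is required to be convex and to lie in an open hemisphere.

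\subsection*{Balanced graphs}

Our tool resembles, and takes its name from, one in the work of Fillastre and Seppi \cite{FS} on Wolpert's formula. They consider weighted geodesic graphs on a hyperbolic surface which are \emph{balanced}, in the sense that the weighted edge directions add up to zero at each vertex. Summing the weighted contributions of the edges crossed by a path then gives a quantity which depends only on the homotopy class of the path. The cup product of two cocycles obtained in this way is a sum of explicit local terms.

Our argument on the sphere has two similar steps. Put one vertex at the north pole and let the others slide along their meridians. In homogeneous coordinates, the convexity of the faces becomes a system of linear inequalities in the heights $z_v$ of the vertices. If this system has no solution, linear programming duality produces weights $w_{f,v}$, one for each corner of each face, such that
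\begin{equation}\label{eq intro}
\sum_{f\ni v}w_{f,v}=0\qquad\text{and}\qquad\sum_{v\in f}w_{f,v}\,q_v=0~,
\end{equation}
where $q_v\in\R^2$ is the horizontal part of the vertex $v$. These are the balance conditions for a weighted graph. Since the sphere is simply connected, the sum along paths defines a \emph{potential}, which is a second height function $u$ on the vertices.

The gain is that the sign conditions on the weights become a mean value inequality for $u$. Such an inequality survives if one replaces $u$ by $0$ on a component of $\{u>0\}$, an operation which is hard to see on the weights. Pairing the truncated potential with the original heights gives a sum of local terms which have the same sign and add up to zero. This is the source of the contradiction.

\subsection*{Motivations}

The first motivation is that the method which works on the other surfaces is not available on the sphere. That method parametrizes triangulations by positive edge weights, through the theorem of Tutte \cite{Tut} and its extensions to non-positive curvature; see \cite{CdV,LWZ}, and \cite{LL} for cell decompositions. On the sphere, equilibrium positions for given weights are neither unique nor stable.

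To our knowledge, the previous results on the sphere are the following. Cairns \cite{Cai} proved connectedness. Awartani and Henderson \cite{AH} showed that certain large subspaces can be deformed into a copy of $\SO(3)$, by pushing the vertices along meridians into one hemisphere. Erickson and Howard \cite{EH} characterized by a linear program the triangulations for which such a push exists. Luo, Wu and Zhu \cite{LWZsphere} determined the homotopy type of the subspace of Delaunay triangulations.

The second motivation comes from convex geometry. A geodesic decomposition of $\Sph$ into convex polygons is the same thing as a complete fan of pointed cones in $\R^3$. In the simplicial case these fans are the \emph{flattenings} which appear in the smoothing theory of triangulated manifolds \cite{Kui}. A complete fan need not come from a convex polytope, so Steinitz's theorem does not describe the space of such fans.

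\subsection*{Main result}

Let $G$ be a cell decomposition of an oriented $2$-sphere whose $1$-skeleton is a simple $3$-connected graph. We denote by $X(G)$ the space of its orientation-preserving realizations on $\Sph$ in which every face is a strictly convex polygon contained in an open hemisphere.

\begin{theorem*}
If $G$ has $n$ vertices, then $X(G)$ is $\SO(3)$-equivariantly diffeomorphic to
$$\SO(3)\times\R^{2n-3}~.$$
In particular, every $\SO(3)$-orbit is a deformation retract of $X(G)$.
\end{theorem*}

When $G$ is a triangulation, the last sentence is the conjecture of \cite{CHHS} for the sphere. Together with \cite{EL,LWZtori,LWZ}, it settles the conjecture for all closed orientable surfaces of constant curvature. The theorem also implies that the space of ray generators of complete fans in $\R^3$ of a given combinatorial type, taken modulo $\GL(3,\R)$, is contractible.

The proof shows that deleting an edge does not change the homotopy type of $X(G)$, as long as the graph stays $3$-connected. One then reduces to a pyramid by flips. Deformations along meridians are taken from \cite{AH}, and their use in a linear program from \cite{EH}. In the plane, the corresponding motions were used to make faces convex in \cite{Ala,Kle}, where their existence is a planar fact close to Tutte's theorem. The passage from weights to a potential is also a relative of the Maxwell--Cremona correspondence and of the T-graphs of \cite{KS}. What is new here is Proposition \ref{prop corner} and its proof by truncation.

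\section{Spaces of realizations}

In this section we define the spaces under study, and compute their homotopy type in one simple case.

\subsection*{Polyhedral decompositions}

A finite cell decomposition $G$ of an oriented $2$-sphere is \emph{polyhedral} if every face is bounded by a simple cycle of length at least $3$, and two distinct closed faces are disjoint, or meet in one vertex, or meet in one edge. This is well known to be equivalent to the $1$-skeleton being simple and $3$-connected. We will use the following immediate consequence:
\begin{equation}\label{eq polyhedral}
\text{two non-consecutive vertices of a face lie on no other common face.}
\end{equation}
Adding a diagonal to a face of a polyhedral decomposition gives a polyhedral decomposition. A \emph{triangulation} is a polyhedral decomposition whose faces are triangles.

Let $V$ be the vertex set. A \emph{positive triple} consists of three distinct vertices of one face, listed in the cyclic order of its oriented boundary. Suppose that $p:V\to\R^3$ satisfies
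\begin{equation}\label{eq det}
\det(p_i,p_j,p_k)>0\qquad\text{for every positive triple }(i,j,k)~.
\end{equation}
For each oriented edge $ij$ of a face $f$, the form $\det(p_i,p_j,\cdot)$ is positive on the other vertices of $f$. The sum of these forms is positive on all the vertices of $f$. Hence $f$ spans a strictly convex spherical polygon in an open hemisphere. The resulting map to $\Sph$ preserves the orientation of each face. It is therefore a branched covering, and it is a homeomorphism exactly when its degree is one.

\begin{defi}
A \emph{realization} of $G$ is a map $p:V\to\R^3$ satisfying \eqref{eq det} whose degree is one. We denote by $\hX(G)$ the space of realizations, and by $X(G)$ the subspace where all the $p_v$ are unit vectors.
\end{defi}

Thus $\hX(G)\cong X(G)\times(0,\infty)^V$. The degree is locally constant, so $\hX(G)$ is a union of components of the open set \eqref{eq det}.

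\subsection*{Deformations along meridians}

Fix a vertex $c$. Two maps $p,p':V\to\R^3$ with $p_c\neq0$ are \emph{$c$-equivalent} if $p'_c=p_c$ and $p'_v-p_v\in\R p_c$ for every $v$. The equivalence classes are the fibres of an affine bundle $\pi_c$ over a manifold. Every determinant $\det(p_i,p_j,p_k)$ is an affine function on each fibre, and it is constant on each fibre if $c\in\{i,j,k\}$.

It follows that $\hX(G)$ meets each fibre in a convex set. It also follows that a map which satisfies \eqref{eq det} and is $c$-equivalent to a realization is itself a realization.

\begin{lemma}\label{lemma fibres}
Let $U$ be an open set of maps which meets every fibre of $\pi_c$ in a convex set. Then $\pi_c:U\to\pi_c(U)$ is a homotopy equivalence. In particular, if $U'\subset U$ are two such sets with the same image, then the inclusion is a homotopy equivalence.
\end{lemma}

\begin{proof}
Since $U$ is open, there are local sections over $\pi_c(U)$ with values in $U$. A partition of unity gives a global one, and $U$ retracts onto it linearly in each fibre.
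\end{proof}

\subsection*{Pyramids}

We say that $G$ has \emph{property $(\star)$} if $\hX(G)$ is non-empty and the orbit maps $\SO(3)\to\hX(G)$ are homotopy equivalences. Let $W_n$ be the boundary of the pyramid over an $(n-1)$-gon, where $n\geq4$.

\begin{lemma}\label{lemma pyramid}
$W_n$ has property $(\star)$.
\end{lemma}

\begin{proof}
Let $c$ be the apex. For a realization, the projections $q_1,\dots,q_{n-1}$ of the other vertices to $p_c^\perp$ turn once around the origin, by angles in $(0,\pi)$. Conversely, any such projections come from a realization, namely $p_i=q_i-|q_i|\,p_c/|p_c|$.

A point of $\pi_c(\hX(W_n))$ is therefore given by the frame defined by $p_c$ and $q_1$, the lengths of $p_c$ and of the $q_i$, and $n-1$ angles in $(0,\pi)$ with sum $2\pi$. So this space is equivariantly the product of $\SO(3)$ and a convex set. We conclude by Lemma \ref{lemma fibres}.
\end{proof}

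\section{Some properties of longitudes}\label{sec longitudes}

Fix a realization $p$ of a polyhedral decomposition $G$, and a vertex $c$. We identify $G$ with its image in $\Sph$. After a rotation we can write
$$p_v=(q_v,z_v)\in\R^2\times\R~,\qquad q_c=0~,\quad z_c>0~,$$
so that $c$ is the north pole. Let $[\cdot,\cdot]$ be the determinant on $\R^2$. For a triple $\tau=(i,j,k)$ and a function $y$ on the vertices, set
$$D_\tau(y)=y_i[q_j,q_k]+y_j[q_k,q_i]+y_k[q_i,q_j]~.$$
Then $D_\tau(z)=\det(p_i,p_j,p_k)$. The form $D_\tau$ vanishes on the functions $y_v=\ell(q_v)$ with $\ell$ linear.

The \emph{longitude} of $(q,z)$ is the argument of $q$. We say \emph{right} for increasing longitude, and \emph{above} for closer to the north pole on the same meridian. Longitudes are compared in the universal cover of the sphere minus the poles. We make no genericity assumption: an edge may lie on a meridian, and the south pole may be a vertex or lie on an edge.

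\subsection*{Three kinds of faces}

A closed face is \emph{northern} if it contains the north pole, \emph{southern} if it contains the south pole, and \emph{ordinary} otherwise. No face contains both poles.

A face containing a pole is star-shaped with respect to it, and its edges which miss the pole are transverse to the meridians. Hence the union of the northern faces is the region on or above a cycle $\Lambda$ which meets each meridian once. Likewise, the union of the southern faces is the region on or below a cycle $\Lambda'$. These two cycles may touch. Along $\Lambda'$, one passes from a southern face to another only at an end of an edge containing the south pole.

The vectors $q_v$ of an ordinary face lie in an open half-plane. We will cut the ordinary faces along diagonals into \emph{ordinary triangles}. An edge is \emph{vertical} if it lies on a meridian and misses the poles. Such an edge has an ordinary triangle on each side.

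A vertex $k$ of an ordinary triangle $ijk$ is \emph{middle} if its longitude is strictly between those of $i$ and $j$. It is \emph{extreme} if its longitude is outside the closed interval which they bound. Otherwise it is an end of a vertical edge of the triangle. In these three cases the product
\begin{equation}\label{eq product}
[q_j,q_k]\,[q_k,q_i]
\end{equation}
is respectively positive, negative and zero. If $k$ is middle, then $q_k=\alpha q_i+\alpha' q_j$ with $\alpha,\alpha'>0$.

\subsection*{The vertical order}

Let $t$ and $t'$ be distinct lifts of ordinary triangles to the universal cover. Suppose that their open intervals of longitudes overlap. Since their interiors are disjoint, one of them lies above the other over the whole overlap. We write $t\prec t'$ if $t'$ is the upper one. The next fact is classical; compare \cite{GY}.

\begin{lemma}\label{lemma acyclic}
The relation $\prec$ has no cycle.
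\end{lemma}

\begin{proof}
A shortest cycle would have length at least three. Let $t$ be a member of it whose interval ends furthest to the left. The predecessor $t^-$ and the successor $t^+$ of $t$ both meet the meridians just before the right end of this interval. On these meridians $t^-$ is below $t$, and $t$ is below $t^+$. So $t^-\prec t^+$, and the cycle can be shortened.
\end{proof}

\subsection*{Reduction to triangles}

The following lemma allows us to treat ordinary faces with any number of sides.

\begin{lemma}\label{lemma uncross}
Let $f$ be an ordinary face, and let $\varphi$ be a non-negative combination of the forms $D_\tau$, where $\tau$ runs over the positive triples of $f$. Then $f$ can be cut along diagonals into triangles $t$ in such a way that $\varphi=\sum_t\mu_tD_t$, with $\mu_t\geq0$.
\end{lemma}

\begin{proof}
After a rotation and a rescaling of each $p_v$, we can assume that $q_v=(1,s_v)$ on $f$. The points $(s_v,z_v)$ then form a strictly convex plane polygon, oriented counterclockwise. Call a function $y$ on the vertices of $f$ \emph{admissible} if $D_\tau(y)\geq0$ for all the positive triples of $f$. We prove the conclusion for every linear form $\varphi$ which is non-negative on admissible functions, by induction on the number of vertices.

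Such a form vanishes on the affine functions of $s$. If $f$ is a triangle, $\varphi$ is therefore a multiple of $D_f$, and the multiple is non-negative because $z$ is admissible.

Otherwise, choose a leftmost and a rightmost vertex, and subtract an affine function so that $z$ vanishes at both. At the other vertices, $z$ is positive on the upper chain and negative on the lower chain. Write $\varphi(y)=\sum_v\varphi_vy_v$. Since $\varphi(z)\geq0$, one of these other vertices $v$ satisfies $\varphi_vz_v\geq0$.

Let $t=(v^-,v,v^+)$ be formed by $v$ and its neighbours. Then $s_v$ lies in the closed interval bounded by $s_{v^-}$ and $s_{v^+}$, and these two numbers are distinct by strict convexity. The coefficient of $y_v$ in $D_t$ is $s_{v^-}-s_{v^+}$, which has the sign of $z_v$. Hence $\varphi=\mu_tD_t+\varphi'$, where $\mu_t\geq0$ and $\varphi'$ does not involve $y_v$.

Let $y$ be admissible on the polygon obtained by deleting $v$. Extend it to $v$ by linear interpolation between $v^-$ and $v^+$. By multilinearity the extension is admissible on $f$, and $D_t(y)=0$. Thus $\varphi'(y)\geq0$, and the induction hypothesis applies to $\varphi'$.
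\end{proof}

\section{Balanced graphs on the sphere}\label{sec balanced}

In this section we introduce balanced graphs and their potentials. Let $\C$ be a decomposition of the oriented sphere into cells bounded by simple cycles. Suppose that a vector $q_v\in\R^2$ is given at each vertex.

\subsection*{Balanced graphs}

Put a node inside each cell $f$, and join it by an arc to each vertex $v$ of $f$. We call the result the \emph{corner graph} of $\C$. Each of its complementary regions contains exactly one edge of $\C$.

\begin{defi}
A \emph{balanced graph} on $(\C,q)$ is an assignment of real weights $w_{f,v}$ to the arcs of the corner graph which satisfies \eqref{eq intro} at every vertex $v$ and every cell $f$, and such that $w_{f,v}=0$ whenever $q_v=0$.
\end{defi}

\begin{example}\label{example relation}
For each cell $f$, let $\varphi_f$ be a linear combination of forms $D_\tau$, where the triples $\tau$ consist of vertices of $f$ with $q_v\neq0$. Suppose that $\sum_f\varphi_f=0$. Then the coefficients of $\varphi_f(y)=\sum_vw_{f,v}y_v$ form a balanced graph. The first condition in \eqref{eq intro} is the relation itself. The second holds because $D_\tau$ vanishes on linear functions of $q$.
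\end{example}

\subsection*{Construction of the potential}

A \emph{potential} is a family of linear forms $m_e$ on $\R^2$, indexed by the edges of $\C$, with the following property. At each vertex $v$, all the forms $m_e$ with $e\ni v$ take the same value $u_v$ on $q_v$, and they are all equal if $q_v=0$.

Let $e$ and $e'$ be the edges which precede and follow $v$ on the oriented boundary of $f$. We relate weights and potentials by
\begin{equation}\label{eq jump}
m_{e'}-m_e=w_{f,v}\,[q_v,\cdot\,]~.
\end{equation}

\begin{lemma}\label{lemma potential}
Equation \eqref{eq jump} defines a bijection between balanced graphs and potentials, the latter being taken up to the addition of a common linear form.
\end{lemma}

\begin{proof}
Given a balanced graph, we sum along paths, as is also done in \cite{FS}. Fix a region of the corner graph, and join it to the region of an edge $e$ by a path transverse to the corner graph. Define $m_e$ as the sum of the jumps \eqref{eq jump} over the arcs crossed, with signs given by the direction of crossing. A small loop around a vertex or a node contributes zero, by \eqref{eq intro}. As the sphere is simply connected, $m_e$ does not depend on the path. The jumps at $v$ vanish on $q_v$, and they are zero if $q_v=0$. So $m$ is a potential.

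Conversely, let $m$ be a potential. If $q_v\neq0$, the form $m_{e'}-m_e$ vanishes on $q_v$, so it is a unique multiple of $[q_v,\cdot\,]$. If $q_v=0$ it is zero, and we put $w_{f,v}=0$. The differences add up to zero around each vertex and around each cell, which gives \eqref{eq intro}.
\end{proof}

\subsection*{A pairing formula}

For a balanced graph, write $\varphi_f(y)=\sum_{v\in f}w_{f,v}y_v$. The balance condition at the vertices gives
\begin{equation}\label{eq pairing}
\sum_f\varphi_f(y)=0\qquad\text{for every function }y~.
\end{equation}

Let $t=(i,j,k)$ be a positively oriented triangular cell whose vectors $q_i,q_j,q_k$ span $\R^2$. These vectors satisfy a single linear relation up to scale, so $\varphi_t=\mu_tD_t$ for a unique real number $\mu_t$. In particular $w_{t,j}=\mu_t[q_k,q_i]$. Evaluating the jump \eqref{eq jump} at $j$ on the vector $q_k$, we obtain
\begin{equation}\label{eq local}
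u_k-m_{ij}(q_k)=\mu_t\,[q_j,q_k]\,[q_k,q_i]~.
\end{equation}
This holds for each of the three cyclic labellings of $t$. For an ordinary triangle with $\mu_t\geq0$, the sign of \eqref{eq product} yields:
\begin{align}
u_k&\geq m_{ij}(q_k)=\alpha u_i+\alpha' u_j\quad(\alpha,\alpha'>0)&&\text{if $k$ is middle,}\label{eq middle}\\
u_k&\leq m_{ij}(q_k)&&\text{if $k$ is extreme.}\label{eq extreme}
\end{align}
Note also that $u$ has the same sign at the two ends of a vertical edge, because $m_e$ is linear.

\begin{remark}
Suppose that $\C$ is a triangulation and that $[q_i,q_j]\neq0$ on every edge. Then every function $u$ comes from a potential, and \eqref{eq pairing} reads
$$\sum_{t=(i,j,k)}\frac{D_t(u)\,D_t(y)}{[q_i,q_j]\,[q_j,q_k]\,[q_k,q_i]}=0~.$$
This identity plays for us the part of the generalized Wolpert formula of \cite{FS}. It writes a global pairing as a sum of local terms, and here the pairing vanishes because the sphere has no first cohomology.
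\end{remark}

\section{Making a corner convex}

Let $G$ be a polyhedral decomposition. Let $ca$ be an edge such that the decomposition $G'$ obtained by deleting it is still polyhedral. The two faces of $G$ adjacent to $ca$ merge into a face $F$ of $G'$. We write its oriented boundary as
$$c,\ c^+,\ \dots,\ a^-,\ a,\ a^+,\ \dots,\ c^-~,$$
where possibly $c^+=a^-$ or $a^+=c^-$.

\begin{prop}\label{prop corner}
Every realization $p$ of $G$ is $c$-equivalent to a realization $p'$ of $G$ such that $\det(p'_{a^-},p'_a,p'_{a^+})>0$.
\end{prop}

The proof occupies the rest of this section. We use the notation of Section \ref{sec longitudes}, and we suppose that no such $p'$ exists.

\subsection*{The obstruction is a balanced graph}

Let $\mathcal T$ consist of the triple $\tau_0=(a^-,a,a^+)$ and of the positive triples of $G$ which contain no vertex at a pole. The determinant of a triple containing a vertex at a pole does not depend on the heights of its other two vertices. Therefore a solution $y$ of the system
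$$D_\tau(y)>0~,\qquad\tau\in\mathcal T~,$$
completed by the original heights at the poles, would give a realization $p'$ as required. So this system has no solution.

Gordan's theorem \cite[Section 7.8]{Sch} states that finitely many linear forms on a finite-dimensional real vector space have a common positive point, unless a non-trivial non-negative combination of them vanishes. We thus obtain numbers $\mu_\tau\geq0$, not all zero, such that
$$\sum_{\tau\in\mathcal T}\mu_\tau D_\tau=0~.$$
Evaluating on $z$ shows that $\mu_{\tau_0}>0$.

Group the terms according to the faces of $G'$, and apply Lemma \ref{lemma uncross} to each ordinary face. Let $\C$ be the resulting subdivision of $G'$. Its cells are the faces of $G'$ containing $c$, which we again call northern, the southern faces, and the ordinary triangles. By Example \ref{example relation} we get a balanced graph on $\C$, with $\mu_t\geq0$ on every ordinary triangle.

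Let $m$ be its potential. All the edges of $\C$ at $c$ carry the same form, and we normalize this form to be zero.

\begin{lemma}\label{lemma link}
The function $u$ vanishes at the neighbours of $c$ in $G'$, it is non-negative on $\Lambda$, and $u_a>0$.
\end{lemma}

\begin{proof}
The first claim is the normalization. Let $f$ be a northern cell, and order its vertices other than $c$ along its oriented boundary, that is, from left to right. By \eqref{eq jump},
$$u_v=\sum_{x<v}w_{f,x}[q_x,q_v]~.$$
A triple $\tau=(i,j,k)$ of $f$ with $i<j<k$ contributes to this sum
$$\mu_\tau[q_j,q_k][q_i,q_v]\quad\text{if }i<v\leq j~,\qquad\quad\mu_\tau[q_i,q_j][q_v,q_k]\quad\text{if }j\leq v<k~,$$
and zero otherwise. If $\tau$ lies in a face of $G$, all these brackets are positive, since the angle of that face at $c$ is less than $\pi$. The triple $\tau_0$ contributes only at $v=a$, where it gives $\mu_{\tau_0}[q_{a^-},q_a][q_a,q_{a^+}]>0$.
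\end{proof}

\subsection*{Truncation of the potential}

We now show that $u$ is non-negative everywhere. The first step is that negative values would separate the poles.

\begin{lemma}\label{lemma cycle}
If $u$ takes a negative value, then there is a closed edge path $\gamma$ in $\C$ which avoids the poles, has non-zero winding number around the axis, and has $u<0$ at all its vertices.
\end{lemma}

\begin{proof}
Let $u_v<0$. Then $q_v\neq0$, and $v\notin\Lambda$. Move up from $v$ along vertical edges for as long as possible. We reach a vertex $v'$, possibly equal to $v$, with $u_{v'}<0$.

Since $v'$ is on or above $\Lambda'$ and strictly below $\Lambda$, the meridian going up from $v'$ enters the interior of an ordinary triangle $t(v)$. In this triangle $v'$ is middle, and the other two vertices are extreme. By \eqref{eq middle}, one of these two has $u<0$. Call it $N(v)$.

Iterating $N$, we eventually run through a closed edge path $\gamma$ with negative vertices, made of vertical edges and of sides of ordinary triangles. Lift it to the universal cover, along with the triangles. The meridian of $N(v)$ meets $t(v)$ only at $N(v)$. It meets $t(N(v))$ in a non-degenerate segment which starts at or above $N(v)$, and its longitude is interior to the interval of $t(N(v))$. Looking at nearby meridians on the side of $t(v)$, we find
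$$t(v)\prec t(N(v))~.$$
By Lemma \ref{lemma acyclic}, the lift of $\gamma$ is not closed.
\end{proof}

\begin{lemma}\label{lemma nonnegative}
The function $u$ is non-negative.
\end{lemma}

\begin{proof}
Suppose not, and take $\gamma$ as in Lemma \ref{lemma cycle}. It separates the two poles, and it is disjoint from the northern cells. Let $\Omega$ be the set of vertices which can be joined to $\Lambda$ by an edge path of $\C$, possibly constant, along which $u>0$ at every vertex.

The set $\Omega$ lies in the component of the north pole in $\Sph\setminus\gamma$. A vertex of a southern face either lies on $\gamma$, or can be joined to the south pole through the interior of that face without meeting $\gamma$. Hence no vertex of a southern face belongs to $\Omega$.

Let $ij$ be an edge with $i\in\Omega$ and $j\notin\Omega$. Then $u_i>0\geq u_j$, so this edge is not vertical. It does not contain the south pole, by the previous paragraph. It does not contain the north pole, by Lemma \ref{lemma link}. So $q_i$ and $q_j$ are linearly independent.

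Set $\wt u=0$ on $\Omega$ and $\wt u=u$ elsewhere. Define $\wt m_e$ as follows:
\begin{itemize}
\item if $e$ has no end in $\Omega$, then $\wt m_e=m_e$;
\item if $e$ has both ends in $\Omega$, then $\wt m_e=0$;
\item otherwise, $\wt m_e$ is the linear form which takes the values $\wt u$ at the two ends.
\end{itemize}
This is a potential with vertex values $\wt u$. By Lemma \ref{lemma potential} it defines a new balanced graph, with forms $\wt\varphi_f$. We determine the sign of $\wt\varphi_f(z)$ cell by cell.

On a northern cell $\wt m=0$, because $\wt u$ vanishes on $\Lambda$. So $\wt\varphi_f=0$. On a southern face nothing has changed, so $\wt\varphi_f$ is a non-negative combination of forms $D_\tau$ of positive triples.

On an ordinary triangle $t$ we have $\wt\varphi_t=\wt\mu_tD_t$, and we claim that $\wt\mu_t\geq0$. This is clear if $t$ has no vertex in $\Omega$, or three of them. Otherwise, label $t=(i,j,k)$ so that $k$ is alone on its side of $\Omega$. Neither edge at $k$ is vertical, so $k$ is middle or extreme. By \eqref{eq local}, we must check that
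$$\delta=\wt u_k-\wt m_{ij}(q_k)$$
is non-negative if $k$ is middle, and non-positive if $k$ is extreme.
\begin{enumerate}
\item Suppose that $k\in\Omega$ and $i,j\notin\Omega$. Then $u_i,u_j\leq0$ and $\delta=-m_{ij}(q_k)$. If $k$ is middle, then $\delta=-\alpha u_i-\alpha' u_j\geq0$. If $k$ is extreme, then \eqref{eq extreme} gives $\delta\leq-u_k<0$.
\item Suppose that $i,j\in\Omega$ and $k\notin\Omega$. Then $\delta=u_k\leq0$. The vertex $k$ cannot be middle, since \eqref{eq middle} would give $u_k>0$. So it is extreme.
\end{enumerate}
This proves the claim.

Every $\wt\varphi_f$ is thus a non-negative combination of forms which are positive at $z$. By the pairing formula \eqref{eq pairing} with $y=z$, all the $\wt\varphi_f$ vanish. So $\wt m$ is constant, hence zero, and $\wt u=0$. But $\wt u=u<0$ on $\gamma$, a contradiction.
\end{proof}

\subsection*{The case of a non-negative potential}

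It remains to reach a contradiction from $u\geq0$. This is where the hypothesis on $G'$ is used. We call a vertex \emph{null} if $u$ vanishes there, and \emph{positive} otherwise.

\begin{lemma}\label{lemma null}
\begin{enumerate}
\item If an ordinary triangle has a null vertex which is not extreme, then its three vertices are null.
\item The ends of any edge containing the south pole are null.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If the null vertex is middle, apply \eqref{eq middle}. Otherwise it is an end of a vertical edge $e$, whose other end is then null too. Let $k$ and $k'$ be the third vertices of the two triangles adjacent to $e$. They are extreme, so \eqref{eq extreme} gives $m_e(q_k)\geq u_k\geq0$ and $m_e(q_{k'})\geq u_{k'}\geq0$. The form $m_e$ vanishes on the meridian of $e$, and $k,k'$ are on opposite sides of it. Hence $m_e=0$ and $u_k=u_{k'}=0$.

(2) If the pole is interior to an edge, the vectors $q_v$ at its two ends have opposite directions. A linear form which is non-negative on both vanishes on both. If the pole is a vertex, it is null, and all the edges at this vertex carry the same form. This form is non-negative on the vectors $q_v$ of the neighbours, which are not contained in a closed half-plane. So it is zero.
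\end{proof}

Follow $\Lambda$ from left to right. Let $l$ be the last null vertex before $a$, and let $r$ be the first null vertex after $a$. Since $c^+$ and $c^-$ are null, $l$ and $r$ are distinct vertices of $F$. They are not consecutive on $F$, as they are separated by $a$ on one side and by $c$ on the other. We will show that they lie on a face of $G'$ which is not northern. This contradicts \eqref{eq polyhedral}, and so it will complete the proof of Proposition \ref{prop corner}.

We first construct a path $\beta$ starting at $l$. Let $lv_0$ be the edge of $\Lambda$ going right from $l$, so that $v_0$ is positive. Turning downwards around $l$, list the next edges $lv_1,lv_2,\dots$ of $\C$. Suppose that $v_j$ is positive and to the right of $l$, and that the cell below $lv_j$ is an ordinary triangle $lv_jv_{j+1}$. By Lemma \ref{lemma null}(1), $l$ is extreme in this triangle, so $v_{j+1}$ is also to the right of $l$. As we cannot turn all the way around $l$ in this manner, we reach a first index $i$ for which one of the following holds.
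\begin{itemize}
\item The vertex $v_i$ is null. Then we let $\beta$ be the edge $lv_i$. It is a side of an ordinary triangle.
\item The vertex $v_i$ is positive, and the cell below $lv_i$ is southern. Then $lv_i$ is an edge of $\Lambda'$. We let $\beta$ be the arc of $\Lambda'$ which starts with this edge and stops at the next null vertex, after at most one full turn. By Lemma \ref{lemma null}(2), $\beta$ lies in a single southern face.
\end{itemize}
In both cases, $\beta$ goes strictly to the right from $l$ to a null vertex $l'$, its interior vertices are positive, and it lies in a face of $G'$ which is not northern. Moreover, the cells at $l$ between $\Lambda$ and $\beta$ are the triangles $lv_jv_{j+1}$ with $j<i$, and each of them has a positive vertex.

We claim that $l'=r$. In the universal cover, let $B$ be the set of points on or above $\beta$ whose longitude is greater than that of $l$ and at most that of $l'$. Call a null vertex $v\in B$ \emph{bad} if $v\neq l'$, or if $v=l'$ and $l'\notin\Lambda$. If there is no bad vertex, then $l'$ is the first null vertex after $l$ on $\Lambda$, which is the claim.

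Suppose that there is a bad vertex, and choose one, $v$, with minimal longitude. If $v\neq l'$, then $v$ is strictly above $\beta$, and we take a short meridian arc going down from $v$. If $v=l'$, we take a short meridian arc going up from $v$. Apart from $v$, this arc lies strictly between $\beta$ and $\Lambda$. So the cell $t$ immediately to its left is an ordinary triangle lying above $\beta$.

The vertex $v$ is not extreme in $t$, because $t$ contains the arc. By Lemma \ref{lemma null}(1), all the vertices of $t$ are null. Let $v^*$ be a leftmost one. It is strictly to the left of $v$. To the left of $v$, the triangle $t$ stays between $\beta$ and $\Lambda$, which meet at $l$. Hence either $v^*\in B$ or $v^*=l$. In the first case $v^*$ is bad, against the minimality of $v$. In the second case $t$ is one of the triangles $lv_jv_{j+1}$ with $j<i$, and so it has a positive vertex. Both are impossible.

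Thus $l'=r$, and Proposition \ref{prop corner} is proved.\qed

\section{Proof of the main theorem}

We first deduce that deleting an edge preserves the homotopy type.

\begin{prop}\label{prop edge}
Let $G$ and $G'$ be polyhedral decompositions, where $G'$ is obtained from $G$ by deleting an edge. Then the inclusion $\hX(G')\subset\hX(G)$ is a homotopy equivalence.
\end{prop}

\begin{proof}
Keep the notation of the previous section, and set
$$C_a(p)=\det(p_{a^-},p_a,p_{a^+})~,\qquad C_c(p)=\det(p_{c^-},p_c,p_{c^+})~.$$
We first check that $\hX(G')$ is the subset of $\hX(G)$ where $C_a>0$ and $C_c>0$. One inclusion is clear. For the other, put $c$ at the north pole. The longitude increases along $F$ from $c^+$ to $c^-$ by less than $2\pi$, and $C_c>0$ says that it increases by less than $\pi$. We can then normalize $q_v=(1,s_v)$ along this chain, with $s_v$ increasing. The heights are strictly convex as a function of $s_v$ at each interior vertex of the chain: at $a$ because $C_a>0$, and elsewhere because $p\in\hX(G)$. So they are strictly convex along the whole chain, and all the positive triples of $F$ satisfy \eqref{eq det}. The degree is unchanged, so $p\in\hX(G')$.

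Now consider the inclusions
$$\hX(G')\ \subset\ U=\{p\in\hX(G):C_a(p)>0\}\ \subset\ \hX(G)~.$$
The sets $U$ and $\hX(G)$ are open and meet the fibres of $\pi_c$ in convex sets. They have the same image under $\pi_c$, by Proposition \ref{prop corner}. So the second inclusion is a homotopy equivalence, by Lemma \ref{lemma fibres}.

For the first inclusion, use $\pi_a$. The function $C_a$ is constant on its fibres, and $C_c$ is affine on them. By Proposition \ref{prop corner}, with the roles of $a$ and $c$ exchanged, $\hX(G')$ and $U$ have the same image under $\pi_a$. Lemma \ref{lemma fibres} applies again.
\end{proof}

We need two classical results. A \emph{flip} in a triangulation replaces an edge by the other diagonal of the quadrilateral formed by its two faces, provided that this diagonal is not already an edge. By Wagner's theorem \cite{Wag}, any two triangulations of the sphere with the same number of vertices are related, up to isomorphism, by a sequence of flips. By Stallings' theorem \cite{Sta}, the product of two contractible smooth manifolds without boundary, of positive dimensions adding up to at least $5$, is diffeomorphic to a Euclidean space.

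We can now prove the result announced in the introduction.

\begin{theorem*}
Let $G$ be a polyhedral decomposition of the oriented sphere with $n$ vertices. Then $X(G)$ is $\SO(3)$-equivariantly diffeomorphic to $\SO(3)\times\R^{2n-3}$.
\end{theorem*}

\begin{proof}
The inclusion in Proposition \ref{prop edge} is $\SO(3)$-equivariant. So property $(\star)$ is unaffected by adding or deleting an edge within the class of polyhedral decompositions. It is also unaffected by reversing the orientation, as one sees by applying a reflection.

It is unaffected by a flip too. Indeed, deleting the edge to be flipped leaves a quadrilateral, and no other face contains two opposite vertices of it. The intermediate decomposition is therefore polyhedral.

By adding diagonals, we turn $G$ and the pyramid $W_n$ into triangulations with $n$ vertices, and these are related by flips. Hence $G$ has property $(\star)$, by Lemma \ref{lemma pyramid}. The same is true with $X(G)$ in place of $\hX(G)$.

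Fix a positive triple $(i,j,k)$. Let $Y\subset X(G)$ be the set of realizations for which $(p_i,p_j,p_k)$ is the standard basis. It is an open subset of $(\Sph)^{n-3}$. Let $\mathcal U$ be the set of $3\times3$ matrices with unit columns and positive determinant. The map
$$\mathcal U\times Y\to X(G)~,\qquad(A,p)\mapsto\left(\frac{Ap_v}{|Ap_v|}\right)_{v\in V}~,$$
is a diffeomorphism, equivariant for the action of $\SO(3)$ on $\mathcal U$ by left multiplication. By Gram--Schmidt, $\mathcal U$ is equivariantly diffeomorphic to $\SO(3)\times\R^3$. So
$$X(G)\cong\SO(3)\times\R^3\times Y~.$$
Since the orbit maps are homotopy equivalences, all the homotopy groups of the manifold $Y$ are trivial, and $Y$ is contractible. Its dimension is $2n-6\geq2$. By Stallings' theorem, $\R^3\times Y$ is diffeomorphic to $\R^{2n-3}$.
\end{proof}

The same normalization identifies the quotient of $\hX(G)$ by the group of matrices of positive determinant with $Y\times(0,\infty)^{n-3}$. This space is contractible, which is the statement on complete fans made in the introduction.

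\begin{thebibliography}{99}

\bibitem{Ala} S.~Alamdari, P.~Angelini, F.~Barrera-Cruz, T.~M.~Chan, G.~Da~Lozzo, G.~Di~Battista, F.~Frati, P.~Haxell, A.~Lubiw, M.~Patrignani, V.~Roselli, S.~Singla and B.~T.~Wilkinson, \emph{How to morph planar graph drawings}, SIAM J. Comput. 46 (2017), 824--852.

\bibitem{AH} M.~Awartani and D.~W.~Henderson, \emph{Spaces of geodesic triangulations of the sphere}, Trans. Amer. Math. Soc. 304 (1987), 721--732.

\bibitem{BCH} E.~D.~Bloch, R.~Connelly and D.~W.~Henderson, \emph{The space of simplexwise linear homeomorphisms of a convex $2$-disk}, Topology 23 (1984), 161--175.

\bibitem{Cai} S.~S.~Cairns, \emph{Isotopic deformations of geodesic complexes on the $2$-sphere and on the plane}, Ann. of Math. 45 (1944), 207--217.

\bibitem{CdV} Y.~Colin de Verdi\`ere, \emph{Comment rendre g\'eod\'esique une triangulation d'une surface?}, Enseign. Math. 37 (1991), 201--212.

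\bibitem{CHHS} R.~Connelly, D.~W.~Henderson, C.-W.~Ho and M.~Starbird, \emph{On the problems related to linear homeomorphisms, embeddings, and isotopies}, in Continua, decompositions, manifolds (Austin, 1980), Univ. Texas Press, 1983, 229--239.

\bibitem{EH} J.~Erickson and C.~Howard, \emph{Shelling and sinking graphs on the sphere}, Proc. 41st International Symposium on Computational Geometry, 2025.

\bibitem{EL} J.~Erickson and P.~Lin, \emph{Planar and toroidal morphs made easier}, Proc. 29th International Symposium on Graph Drawing and Network Visualization, 2021.

\bibitem{FS} F.~Fillastre and A.~Seppi, \emph{Generalization of a formula of Wolpert for balanced geodesic graphs on closed hyperbolic surfaces}, arXiv:1711.03429.

\bibitem{GY} L.~J.~Guibas and F.~F.~Yao, \emph{On translating a set of rectangles}, Proc. 12th ACM Symposium on Theory of Computing, 1980, 154--160.

\bibitem{Ho} C.-W.~Ho, \emph{On certain homotopy properties of some spaces of linear and piecewise linear homeomorphisms.~I}, Trans. Amer. Math. Soc. 181 (1973), 213--233.

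\bibitem{KS} R.~Kenyon and S.~Sheffield, \emph{Dimers, tilings and trees}, J. Combin. Theory Ser. B 92 (2004), 295--317.

\bibitem{Kle} L.~Kleist, B.~Klemz, A.~Lubiw, L.~Schlipf, F.~Staals and D.~Strash, \emph{Convexity-increasing morphs of planar graphs}, Comput. Geom. 84 (2019), 69--88.

\bibitem{Kui} N.~H.~Kuiper, \emph{On the smoothings of triangulated and combinatorial manifolds}, in Differential and combinatorial topology, Princeton Univ. Press, 1965, 3--22.

\bibitem{LL} Yanwen Luo and Yuan Luo, \emph{Morphing graphs on hyperbolic surfaces}, arXiv:2607.21469.

\bibitem{LWZtori} Y.~Luo, T.~Wu and X.~Zhu, \emph{The deformation spaces of geodesic triangulations of flat tori}, Algebr. Geom. Topol. 24 (2024).

\bibitem{LWZ} Y.~Luo, T.~Wu and X.~Zhu, \emph{The deformation space of geodesic triangulations and generalized Tutte's embedding theorem}, Geom. Topol. 27 (2023).

\bibitem{LWZsphere} Y.~Luo, T.~Wu and X.~Zhu, \emph{The deformation space of Delaunay triangulations of the sphere}, Pacific J. Math. 323 (2023).

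\bibitem{Sch} A.~Schrijver, \emph{Theory of linear and integer programming}, Wiley, 1986.

\bibitem{Sma} S.~Smale, \emph{Diffeomorphisms of the $2$-sphere}, Proc. Amer. Math. Soc. 10 (1959), 621--626.

\bibitem{Sta} J.~Stallings, \emph{The piecewise-linear structure of Euclidean space}, Proc. Cambridge Philos. Soc. 58 (1962), 481--488.

\bibitem{Tut} W.~T.~Tutte, \emph{How to draw a graph}, Proc. London Math. Soc. 13 (1963), 743--767.

\bibitem{Wag} K.~Wagner, \emph{Bemerkungen zum Vierfarbenproblem}, Jahresber. Deutsch. Math.-Verein. 46 (1936), 26--32.

\end{thebibliography}

\end{document}
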